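\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\fB{{\mathfrak B}}
\def\fG{{\mathfrak G}}
\def\fN{{\mathfrak N}}
\def\Br{{\rm Br}}
\def\Nm{{\rm Nm}}
\def\Pic{{\rm Pic}}
\def\Sp{{\rm Sp}}
\def\et{\text{\rm\'et}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Simply connected varieties]
{Insufficiency of Brauer--Manin obstructions on simply connected varieties}
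\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over every number field there is a smooth projective variety with trivial geometric \'etale fundamental group which has no rational point and no Brauer--Manin obstruction.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $X$ be a smooth projective geometrically irreducible variety over a number field $k$. Manin \cite{manin} observed that class field theory confines $X(k)$ to the set $X(\A_k)^{\Br}$ of adelic points orthogonal to $\Br(X)$. One says that the Brauer--Manin obstruction is \emph{insufficient} for $X$ when
\begin{equation}
\label{eq:insuff}
X(k)=\emptyset\qquad\text{and}\qquad X(\A_k)^{\Br}\ne\emptyset.
\end{equation}

The first unconditional example of \eqref{eq:insuff} was found by Skorobogatov \cite{skoro}; it is explained by a finite \'etale cover. Poonen \cite{poonen10} constructed threefolds for which the obstruction is insufficient even when applied to all \'etale covers. Surfaces \cite{hs}, \cite{ctps} and varieties with trivial Albanese variety \cite{smeets} followed. All of these examples have nontrivial geometric fundamental group.

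We call $X$ \emph{simply connected} if $\pi_1^{\et}(X_{\bar k})=1$. Simply connected examples of \eqref{eq:insuff} have long been expected. Sarnak and Wang \cite{sw} and Poonen \cite{poonen01} obtained them from conjectures of Lang, and Smeets \cite{smeets} from the $abc$ conjecture. Kebekus, Pereira, and Smeets \cite{kps} gave an unconditional example over a global function field. Here we settle the question for number fields.

\begin{theo}
\label{main}
Over every number field there is a smooth projective simply connected variety satisfying \eqref{eq:insuff}.
\end{theo}

The proof rests on effectivity. From a finite set of Wang tiles we compute a variety $X$ and explicit open sets of local points. If the tiles admit no periodic tiling, then $X$ is simply connected. If they admit one, then $X$ has an \'etale cover which excludes rational points from certain of these open sets. We have no control over the degree of the cover, but the open sets do not depend on it. If Theorem \ref{main} were false, a search for rational points would therefore certify the absence of periodic tilings, and this is known to be impossible. The steps are listed in Section \ref{sec:steps}.

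Several ideas come from earlier work. Infinite covers of surfaces which are finite on each component of a connected curve were proposed by Bogomolov and Katzarkov \cite{bk} as a way to violate holomorphic convexity; for a counterexample to that property see \cite{openai}. Golod--Shafarevich towers of curves with a split point are due to Chenal \cite{chenal} and to Keller and Pagano \cite{kp}. The bound on split primes in unramified towers is Ihara's \cite{ihara}. Our local systems are variants of the Long--Moody construction \cite{long}. Coprime multiplicities are used to remove fundamental groups in \cite{smeets} and in \cite{hw}, where simply connected surfaces with infinite topological fundamental group are constructed. For the undecidability of the existence of finite quotients of abstract groups, see \cite{bw}.

\begin{rema}
The proof is by contradiction and does not exhibit equations. It concerns the \'etale fundamental group: we do not claim that $X(\C)$ is topologically simply connected, and the case of smooth hypersurfaces remains open.
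\end{rema}

\section{Preliminaries}
\label{sec:prelim}

In this section we fix conventions and collect the tools. Geometric constructions take place over $\bar\Q\subset\C$, and $\pi_1$ denotes the topological fundamental group. An \emph{arc} in a variety is an algebraic point with values in $\bar\Q((s))$. It determines a loop, up to conjugacy. To \emph{ramify it by $e$} is to replace $s$ by $s^e$.

Our constructions must be algorithmic. They use elimination theory, resolution of singularities, semistable reduction of curves, presentations of fundamental groups and of monodromy (by semialgebraic triangulation), and the passage from a subgroup of finite index to a cover (by enumerating covers). General members of families are found by search. ``Sufficiently ample'' refers to the separation of jets of a specified order; on a curve it is a lower bound on the degree.

We use the following results.
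\begin{itemize}
\item[(a)] \cite{vinberg} A pro-$2$ group with $d$ generators, and with relators of depths $d_j\ge2$ in the Zassenhaus filtration, is infinite if $1-dt+\sum t^{d_j}<0$ for some $0<t<1$.
\item[(b)] \cite{gk} It is undecidable whether a finite set of Wang tiles admits a doubly periodic tiling of the plane. Hence the sets which admit none are not recursively enumerable.
\item[(c)] \cite[Lemma 1.5]{nori} Let $Y'\to Y$ be a dominant morphism of smooth connected varieties with connected general fiber $G$. If, outside codimension $2$ in $Y$, each fiber has a smooth point, then $\pi_1(G)\to\pi_1(Y')\to\pi_1(Y)\to1$ is exact.
\item[(d)] \cite{assion}, \cite{wajnryb} For odd $n\ge5$ the action on the homology of the double cover of the disc gives a surjection $B_n\to\Sp_{n-1}(\F_3)$. Its kernel is normally generated by the cube of a half twist and the square of the twist about five points. (The additional relations given there involve five strands, and $B_5/\nc{\sigma_1^3}\cong\Z/3\times\Sp_4(\F_3)$ has center generated by the full twist.)
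\item[(e)] \cite[Theorem D]{bn} Let $X$ be smooth and projective over a number field $k$, with $\Pic(X_{\bar k})$ finitely generated and torsion free. For all $v$ outside a finite set, every element of $\Br(X)$ is constant on $X(k_v)$.
\end{itemize}
We also use the Lefschetz theorem for $\pi_1$ of smooth quasi-projective varieties \cite{gm}. The next lemma is a variant of a result in \cite{dl}.

\begin{lemm}
\label{braids}
Let $F$ be a smooth projective curve, $D\subset F$ a finite set, and $N_1,\ldots,N_r$ line bundles of sufficiently large degrees. Let $\fB$ be the braid group of $F\smallsetminus D$ with $\deg N_i$ points of type $i$. The locus in $\prod|N_i|$ where the sum of the divisors is reduced and disjoint from $D$ has fundamental group
$$\fB_0=\ker\bigl(\fB\to H_1(F,\Z)^r\bigr).$$
\end{lemm}

\begin{proof}
The product of the symmetric powers of $F$ is a bundle over $J=\prod\Pic^{\deg N_i}(F)$. Stratify it by type of collision. By Riemann--Roch, the strata of codimension at most $2$ are smooth over $J$, and the others have codimension at least $3$ in every fiber. So a general complete intersection surface in one fiber deforms equisingularly to the nearby fibers. By Lefschetz it computes the fundamental groups of all of their open strata. Hence the fiberwise universal covers of the open stratum form a covering space locally over $J$. This yields the homotopy exact sequence of a fibration from $\pi_2(J)$ on, and $\pi_2(J)=0$.
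\end{proof}

\begin{lemm}
\label{twists}
Let $\cL$ be a local system, over a field of characteristic $3$, on an open subset $j\colon F^\circ\to F$. Let $t$ be a homeomorphism supported in disjoint discs and annuli (the \emph{pieces}), with a lift to $\cL$ which is the identity outside them. Consider the action of $t$ on $H^1(F,j_*\cL)$.
\begin{itemize}
\item[(i)] If $t$ acts trivially on $H^1$ of each piece, then $t^3=1$. If these groups vanish, then $t=1$.
\item[(ii)] The twist about a disc with boundary monodromy $1$, resp.\ $-1$, has trivial cube, resp.\ trivial square.
\item[(iii)] The half twist of two points with scalar monodromy $\alpha\ne1$ has trivial cube if $\alpha=-1$. Otherwise its order divides that of $-\alpha$.
\item[(iv)] Let a disc contain two punctures, with monodromies satisfying $g_1^2=g_2^2=(g_1g_2)^m=1$. The $m$th power of the half twist acts trivially on $H^1$ of the disc. This group vanishes if $g_1$, $g_2$ commute and have no common eigenvector with eigenvalue $-1$.
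\end{itemize}
\end{lemm}

\begin{proof}
In (i), the kernel of restriction to the pieces consists of classes supported outside them, which $t$ fixes. So $(t-1)^2=0$, and $t=1$ if the restriction is zero. In (ii) and (iii) the image of $t-1$ comes from $H^1_c$ of the disc. There $t$ acts by a scalar: the boundary monodromy in (ii), and $-\alpha^{\pm1}$ in (iii).

In (iv) the group is $H^1(\Z/2*\Z/2,\cL)$, and the homeomorphism sends $g_i$ to $zg_i$, where $z=(g_1g_2)^m$. For a cocycle $c$ put $u=c(z)$. Then $g_iu=-u$, and $c(g_i)$ changes by $u$, which is the coboundary of $-u/2$. The last assertion is checked on characters.
\end{proof}

\section{The main steps}
\label{sec:steps}

In this section we state the output of the construction and deduce Theorem \ref{main}. Given a homomorphism $\rho$ from $\pi_1^{\et}(X)$ to a finite group, we write $\rho_x$ for the Galois representation at a point $x$.

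\begin{theo}
\label{construction}
Fix a number field $k_0$. From a nonempty finite set $\cT$ of Wang tiles one can compute
\begin{itemize}
\item a totally imaginary finite extension $k/k_0$, a smooth projective variety $X$ over $k$ of dimension at least $3$, a point $x_1\in X(k)$, and a finite set $\Sigma$ of finite places;
\item for any given finite place $v$, a nonempty open set $\Omega_v\subset X(k_v)$, containing $x_1$ if $v\in\Sigma$, and if $v\notin\Sigma$ two further nonempty open sets $\Omega_v^0$, $\Omega_v^1$;
\end{itemize}
with the following properties.
\begin{itemize}
\item[(i)] If $\cT$ has no periodic tiling, then $X$ is simply connected.
\item[(ii)] If $\cT$ has a periodic tiling, then there is a homomorphism $\rho$ from $\pi_1^{\et}(X)$ to a finite group such that $\rho_x$ is trivial for $x\in\Omega_v$. For $v\notin\Sigma$ it is unramified for all $x\in X(k_v)$, and it is nontrivial throughout at least one of $\Omega_v^0$, $\Omega_v^1$.
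\end{itemize}
\end{theo}

\noindent\emph{Step 1.} Construct a tower of surfaces which splits over each component of an ample curve, and encode periodic tilings as colorings of dual graphs (Section \ref{sec:tower}).

\medskip\noindent\emph{Step 2.} Attach to each coloring a local system $V$ on a family of curves which does not depend on the coloring (Section \ref{sec:curves}).

\medskip\noindent\emph{Step 3.} Find semistable degenerations of coprime multiplicities (Section \ref{sec:degen}).

\medskip\noindent\emph{Step 4.} Form a local system $W$ from the cohomology of $V$. Local relations satisfied by $W$ define a group $Q$ and the variety $X$ (Section \ref{sec:group}).

\medskip\noindent\emph{Step 5.} Recover a coloring from a finite quotient of $Q$, proving (i) (Section \ref{sec:finite}).

\medskip\noindent\emph{Step 6.} Control the Galois action uniformly in $W$, proving (ii) (Section \ref{sec:local}).

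\medskip
Let (H) be the assertion that no simply connected variety over a finite extension of $k_0$ satisfies \eqref{eq:insuff}.

\begin{lemm}
\label{approx}
Assume {\rm (H)}. Let $k/k_0$ be finite and totally imaginary, and let $X$ be simply connected over $k$, of dimension at least $3$. Then every point of $X(\A_k)^{\Br}$ can be approximated by points of $X(k)$ at any finite set of finite places.
\end{lemm}

\begin{lemm}
\label{ihara}
Given a totally imaginary number field $k$ and a finite set of places, one can compute a disjoint finite set $\Sigma'$ of finite places such that no nontrivial everywhere unramified Galois extension of $k$ splits completely at $\Sigma'$.
\end{lemm}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (H), and apply Theorem \ref{construction} to $\cT$. For each finite set $\Sigma_1\supset\Sigma$, compute $\Sigma'$ disjoint from $\Sigma_1$ as in Lemma \ref{ihara}, and pick $v_0\notin\Sigma_1\cup\Sigma'$. Search, in parallel over all $\Sigma_1$, for two points $x^0$, $x^1\in X(k)$ with
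\begin{equation}
\label{eq:search}
x^j\in\Omega_v\quad(v\in\Sigma\cup\Sigma'),\qquad x^j\in\Omega_{v_0}^j.
\end{equation}

Suppose that $\cT$ has no periodic tiling. Then $X$ is simply connected, so (e) applies. Let $\Sigma_1$ contain the exceptional places. Changing the adelic point $x_1$ at $\Sigma'\cup\{v_0\}$ gives points of $X(\A_k)^{\Br}$ satisfying \eqref{eq:search}. By Lemma \ref{approx} the search succeeds.

Suppose that $\cT$ has a periodic tiling and that the search succeeds. Both $\rho_{x^j}$ are everywhere unramified and split at $\Sigma'$, hence trivial. This contradicts the behavior of $\rho$ at $v_0$.

So the search succeeds exactly when $\cT$ has no periodic tiling, contrary to (b). Thus (H) is false: there is a simply connected $X'$ satisfying \eqref{eq:insuff} over some finite extension $k/k_0$. Its Weil restriction to $k_0$ is smooth, projective, and simply connected, and has no rational point. The Brauer--Manin set of a simply connected variety equals its \'etale Brauer--Manin set, and the latter is preserved by Weil restriction \cite{cl}. So the Weil restriction satisfies \eqref{eq:insuff}.
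\end{proof}

\begin{proof}[Proof of Lemma \ref{approx}]
Let $(x_v)\in X(\A_k)^{\Br}$. Let $O_v\ni x_v$ be compact open sets, for $v$ in a finite set $\Sigma$ containing the finite exceptional places of (e). There are forms with no zero on $X(k_v)$, namely norm forms. Approximating these, we find a smooth geometrically connected curve $G\subset X$ with $G(k_v)=\emptyset$ for $v\in\Sigma$. Add to $\Sigma$ the finitely many other such places, with $O_v=X(k_v)$.

Choose general forms $f$, $g$ of the same degree, with $f$ vanishing on $G$, such that for $v\in\Sigma$ the product $fg$ has no zero on $X(k_v)$ and is a square exactly on $O_v$. This is possible by the $v$-adic Weierstrass approximation theorem and weak approximation on the coefficients. The hypersurface
$$X'=\{fy^2=gz^2\}\subset X\times\PP^1$$
is smooth and ample, so it is simply connected. By weak Lefschetz and Hochschild--Serre, $H^2(X\times\PP^1,\mu_n)\to H^2(X',\mu_n)$ is surjective for all $n$. Hence $\Br(X)\to\Br(X')$ is surjective.

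Lifts of $x_v$ for $v\in\Sigma$, together with points of $G\times\{z=0\}$ elsewhere, give a point of $X'(\A_k)^{\Br}$. By (H), $X'$ has a rational point. Its image lies in each $O_v$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ihara}]
Let $K/k$ be unramified of degree $n$ and split at $\Sigma'$. For $1<s\le2$, Stark's discriminant inequality \cite{stark} gives
$$n\log|d_k|=\log|d_K|\ge 2n\sum_{v\in\Sigma'}\frac{\log Nv}{Nv^s-1}-\frac2s-\frac2{s-1}.$$
The sum over all finite places tends to infinity as $s\to1$. So we can choose $s$ and $\Sigma'$ for which the sum exceeds $\log|d_k|$, and this bounds $n$. List the finitely many remaining nontrivial extensions, and for each one add to $\Sigma'$ a place which does not split in it.
\end{proof}

\section{Towers and tilings}
\label{sec:tower}

In this section we carry out Step 1.

\begin{prop}
\label{tower}
There are a smooth projective surface $S$, a strict normal crossings divisor $T=\bigcup T_a$ supporting an ample divisor, and connected \'etale Galois covers $S_n\to S$ of unbounded degree which split over every $T_a$.
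\end{prop}

\begin{proof}
The twelve lines $(x^4-y^4)(y^4-z^4)(z^4-x^4)=0$ in $\PP^2$ meet in $16$ triple and $3$ quadruple points. Their complement has $b_1=11$ and $b_2=30$. Its fundamental group has a presentation with $11$ generators and $30$ relators lying in the commutator subgroup \cite{randell}.

Blow up the $19$ points. Each of the $31$ boundary components meets at most five others, so its punctured tubular neighborhood has a fundamental group with five generators. For each component, kill the $2^N$th powers of these generators and their left-normed commutators of length $N$. This adds $31(5^N+5)$ relators of depth at least $N$. For $t=2/11$ and large $N$,
$$(1-5t)(1-6t)+31(5^N+5)t^N<0.$$
By (a), the resulting pro-$2$ group is infinite. The $31$ subgroups have finite images in it, since they are nilpotent and generated by finitely many torsion elements.

Choose an open normal subgroup meeting these images trivially. Let $S$ be a resolution of the corresponding branched cover, and $T$ the preimage of the boundary. Smaller open normal subgroups give covers of $S$ which split on a neighborhood of each $T_a$. Since $S\smallsetminus T$ is affine, $T$ supports an ample divisor.
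\end{proof}

Put $\Gamma=\pi_1(S)$, and let $\Gamma_n$ be the group of $S_n\to S$. Let $\Theta$, $\Theta_n$, $\widetilde\Theta$ be the dual graphs of $T$ and of its preimages in $S_n$ and in the universal cover. These are connected by Lefschetz, and $\Theta_n\to\Theta$ is a covering. Let $d$ be the maximal valence in $\Theta$.

A \emph{route} at a vertex $a$ of $\Theta$ is a nonempty subset of $\{1,\ldots,2d\}$ together with, for each of its elements $r$, an edge $\varepsilon(r)$ at $a$ and a number $r^+\in\{1,\ldots,2d\}$. A \emph{color} at a vertex $\omega=(a,b)$ of $\Theta\times\Theta$ consists of a route at $a$, a route at $b$, and a tile of $\cT$ for each pair $(r,r')$ of their elements.

Consider colors at $(a,b)$ and $(a',b)$, where an edge $\varepsilon$ joins $a$ to $a'$. They are \emph{compatible} along $\varepsilon$ if their second routes agree and the following holds at either end. Whenever $\varepsilon(r)=\varepsilon$, the number $r^+$ lies in the first route at the other end, and for all $r'$ the tile $(r^+,r')$ there fits to the right of the tile $(r,r')$. In the second direction we make the same definition, with ``above''. A coloring of $\Theta_n\times\Theta_n$ or $\widetilde\Theta\times\widetilde\Theta$ is \emph{admissible} if it is compatible along all edges.

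\begin{lemm}
\label{tilings}
If $\cT$ has a periodic tiling, then $\Theta_n\times\Theta_n$ has an admissible coloring whenever $|\Gamma_n|$ is large. Conversely, if $\widetilde\Theta\times\widetilde\Theta$ has an admissible coloring invariant under a subgroup of finite index in $\Gamma^2$, then $\cT$ has a periodic tiling.
\end{lemm}

\begin{proof}
Let $\Theta_n$ have $m$ edges. There is a closed walk using each edge two or four times, of any prescribed even length between $2m$ and $4m$. Take the length divisible by the periods. Numbering the visits to each vertex defines routes, and the tiling of the product of two such walks defines the coloring.

For the converse, pass to a product of finite quotient graphs. By connectedness the first route depends only on the first coordinate, and likewise for the second. Each vertex has an edge above every edge at its image in $\Theta$. So we can follow $r\mapsto r^+$ until it closes up, in each factor. The product of the two cycles is a tiled torus.
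\end{proof}

\section{Curves and cubic covers}
\label{sec:curves}

In this section we carry out Step 2. Blow up successively the strict transforms of the surfaces $T_\omega=T_a\times T_b$ in $S\times S$. Let $\zeta_\omega$ define the total transform of the exceptional divisor of $T_\omega$. We disregard the fibers over the finitely many \emph{corners}, the points both of whose coordinates are nodes of $T$.

For each $\omega$, with $c\ge2$ colors, consider the hypersurface
\begin{equation}
\label{eq:colors}
l_1\cdots l_c=\zeta_\omega\, m_1\cdots m_c
\end{equation}
in a $\PP^{2c-1}$-bundle over the blow-up. (The coordinate $m_1$ is twisted by a line bundle so that this makes sense.) Let $Y$ be the fiber product of these hypersurfaces, and put
$$Z_{\omega,i}=\{\zeta_\omega=l_i=0\},\qquad Z=\sum Z_{\omega,i}.$$
Outside codimension $3$, the variety $Y$ is smooth and $Z$ has normal crossings. For $\zeta_\omega\ne0$ the smooth locus of the fiber \eqref{eq:colors} is simply connected, by Lefschetz. So the smooth locus of $Y\smallsetminus Z$ has fundamental group $\Gamma^2$.

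Let $A$ be a sufficiently ample effective divisor with support $T$. Put $P_0=|A|\times|A|$ and $o=(A,A)\in P_0$. Let $H$ be sufficiently ample on $Y$. A point of $P_0\times|H|^{\dim Y-3}$ defines a subscheme $F\subset Y$ lying over a surface $F_1\times F_2\subset S\times S$. Let $P$ be the open set where $F$ is an at most nodal curve in the smooth locus of $Y$, avoids the corners, and meets $Z$ in finitely many smooth points. For smooth $F$ the map $\pi_1(F)\to\Gamma^2$ is surjective, by Lefschetz.

\begin{lemm}
\label{family}
The complement of $P$ has codimension at least $2$. At a general point of a prime divisor of $P$, one of the following holds.
\begin{itemize}
\item[(i)] $F$ is smooth and $Z\cdot F$ has multiplicities at most $2$.
\item[(ii)] $F$ is nodal, $Z\cdot F$ is reduced, and along a transversal arc each node has equation $uv=s$.
\end{itemize}
On the divisor where $F_1$ passes through a given point of $T_a\cap T_{a'}$, for all $b$, $i$, $j$ a point of $F\cap Z_{(a,b),i}$ meets a point of $F\cap Z_{(a',b),j}$, to first order along a transversal arc. The same holds for $F_2$.
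\end{lemm}

\begin{proof}
Suppose that $F_1$ and $F_2$ are smooth and transversal to $T$. Outside codimension $3$, the preimage of $F_1\times F_2$ in $Y$ is smooth and $Z$ has at most two branches on it. The usual count of jets shows that in codimension $1$ the curve $F$ acquires one node, becomes simply tangent to $Z$, or meets the double locus of $Z$.

The remaining divisors come from $P_0$, and there $F$ is a general curve section of the preimage. If $F_1$ has a node off $T$, the preimage has normal crossings in codimension $1$, giving (ii). If $F_1$ is simply tangent to $T$, then $\zeta_\omega$ vanishes to order $2$ on the exceptional curves over the point of tangency. If $F_1$ passes through a node of $T$, we blow up pairs of infinitely near points of $F_1\times F_2$, and the two sections $\zeta_{(a,b)}$, $\zeta_{(a',b)}$ have divisors $E_1+E_2$ and $E_2$. By \eqref{eq:colors} there is a component above $E_2$ for each pair $(i,j)$, and $F$ meets all of them.
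\end{proof}

Fix a line bundle $M$ on $Y$, and then $L$, such that $M$ and $L\otimes M^{-1}$ are sufficiently ample on the curves $F$. Consider forms
$$\Phi=a_0+a_1y+a_2y^2+a_3y^3,\qquad a_0,a_1,a_2\in H^0(F,L),\quad a_3\in H^0(F,L(-Z)),$$
defining curves $C\subset F\times\PP^1$ with projection $\pi\colon C\to F$. Let $I$ be the space of triples $(F,w,[\Phi])$ with $w\in F$ and $a_0(w)=0$. Thus $x=(w,0)$ lies on $C$. For smooth $F$, let $\Delta$ be the restriction of the discriminant of the complete linear system on $F\times\PP^1$. Let $I^\circ\subset I$ be the locus where $F$ and $C$ are smooth and $w\notin Z$.

An admissible coloring of $\Theta_n\times\Theta_n$ defines a local system on $I^\circ$, as follows. Let $F_n$ and $C_n$ be the connected covers induced by $S_n\times S_n$. The preimage of $Z_{\omega,i}$ consists of one copy for each vertex above $\omega$. Keep the copies whose vertex has color $i$; they cut out a divisor $Z'$ on $F_n$. Since $C_n$ contains $Z'\times\{\infty\}$, the divisor
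$$R=\pi^*Z'-Z'\times\{\infty\}$$
is effective, with norm $2Z'$.

Consider line bundles $\cJ$ on $C_n$, with an isomorphism $\cJ^2\cong\cO(R)$ and a compatible isomorphism $\Nm\,\cJ\cong\cO(Z')$. Because $\deg\pi$ is odd, such objects exist and have no nontrivial automorphisms. They form a finite \'etale cover of the locus where $F$ and $C$ are smooth. Each defines a double cover of $C_n\smallsetminus R$. Its fiber over a point $\tilde x$ above $x$ gives a sign representation over $\F_3$. Let $V$ be the direct sum of these lines over all pairs $(\cJ,\tilde x)$. It has the following properties.
\begin{itemize}
\item[(V1)] A meridian of $\{w\in Z_{\omega,i}\}$ acts diagonally. It acts by $-1$ on the lines for which $\tilde x$ approaches a copy with vertex of color $i$, and by $1$ on the others.
\item[(V2)] When $C$ acquires nodes away from $x$ and $R$, the square of each Dehn twist acts trivially. In particular a meridian of $\Delta$ has trivial square.
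\item[(V3)] If a vanishing cycle of $C$ is a connected triple cover of a vanishing cycle of $F$, then its Dehn twist acts trivially.
\end{itemize}
Indeed, (V2) holds for all double covers. In (V3) the cycles lift to $C_n$ and $F_n$. The monodromy of the double cover along the first equals that of its norm along the second, which is trivial.

\begin{lemm}
\label{tube}
The image in $\pi_1(I^\circ)$ of the fundamental group of a punctured tubular neighborhood of the general part of $\{w\in Z_{\omega,i}\}$ is the full preimage of the image of $\pi_1(T_\omega)$ in $\Gamma^2$.
\end{lemm}

\begin{proof}
The divisor is irreducible, with irreducible general fiber over $T_\omega$. So it suffices to show that the group contains the kernel of $\pi_1(I^\circ)\to\Gamma^2$. By (c), applied to the map $w$ to $Y\smallsetminus Z$, this kernel is generated by loops in a general fiber.

The map $w\colon I\to Y$ is smooth. Consider its fiber over a general point of $Z_{\omega,i}$. There the divisor where $F$ is singular is reduced, because $Z\cdot F$ is reduced in Lemma \ref{family}(ii). So is $\Delta$, because a singularity of $C$ at $x$ or at a base point occurs in codimension $2$. A general complete curve in this fiber is therefore transversal to both divisors, and deforms equisingularly to a general curve in a nearby fiber. By Lefschetz, every loop in the nearby fiber can be moved into the tubular neighborhood.
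\end{proof}

\section{Degenerations}
\label{sec:degen}

In this section we carry out Step 3. Let $\cE$ be the vector bundle on $F$ whose fiber at $w$ is $\{\Phi: a_0(w)=0\}$. Let $B\to P$ be the projective bundle of pairs $(F,[\varphi])$ with $\varphi\in H^0(F,\cE\otimes M)$. It is simply connected. The degrees being large, these sections generate $2$-jets. For smooth $F$ put
$$D=Z\cdot F+\varphi^*\Delta.$$
Let $B^\circ$ be the locus where $F$ is smooth and $D$ is a reduced divisor. We call the points of $D$ \emph{punctures}. Via $\varphi$ we regard $V$ as a local system on the family of curves $F\smallsetminus D$. Its monodromy at each puncture has trivial square.

An arc in $B^\circ$ is \emph{good} if $F$ has a model over $\bar\Q[[s]]$ with reduced nodal special fiber, such that
\begin{itemize}
\item the closure of $D$ meets the special fiber at smooth points, with multiplicities at most $2$;
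\item every $V$ is unramified along every component of the special fiber.
\end{itemize}

\begin{prop}
\label{good}
{\rm (i)} At a prime divisor of $B$ along which $F$ is generically smooth, a general transversal arc is good.

{\rm (ii)} For each prime divisor of $P$ along which $F$ is nodal, there are good arcs lying over a transversal arc ramified by $2$, and over one ramified by $9$.
\end{prop}

\begin{proof}
For (i), we may assume that $F$ is as in Lemma \ref{family}(i). We claim that the locus in $I$ where the fiberwise divisor $\Delta+\{w\in Z\}$ has multiplicity at least $j$ has codimension at least $j$, for $j\le3$.

If $Z\cdot F$ is reduced, the divisor is reduced. Its singularities in codimension $2$ come from a cusp of $C$, two nodes, a node at $x$ or at a base point, or a node together with $w\in Z$. Each has multiplicity at most $2$. If $Z\cdot F$ has a double point $z$, the nonreduced components are $w=z$ and $a_2(z)=0$, both of multiplicity $2$. This proves the claim. Since the sections generate $2$-jets, the triples $(F,\varphi,w)$ where $D$ has multiplicity at least $3$ at $w$ have codimension at least $3$. Their image in $B$ contains no divisor, and (i) follows.

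For the first arc in (ii), take $\varphi$ general, and use the model given by $F$ itself. At the nodes $w$, and at a general $w$, the cubic $\varphi(w)$ has distinct roots over each node of $F$. After ramification by $2$, $V$ is unramified along the special fiber by (V2). At finitely many smooth points $w_0$ the cubic over a node has a double root. There $C$ has local equations $y^2=c+\alpha u+\beta v+\cdots$, $uv=s$, with $c$ a coordinate at $w_0$. Exactly two punctures, $c\approx\pm2\sqrt{\alpha\beta s}$, tend to $w_0$. All other punctures stay distinct.

For the second arc, choose $h\in H^0(L\otimes M^{-1})$, sections $\psi_0,\psi_1\in H^0(M)$, and forms $\Phi_0$, $\Phi_1$ with constant terms $h\psi_0$, $h\psi_1$. Put
$$\varphi(w)=\psi_1(w)\Phi_0-\psi_0(w)\Phi_1.$$
The curve attached to $w$ is $C_c=\{\Phi_0=c\Phi_1\}$, where $c=\psi(w)$ and $\psi=\psi_0/\psi_1$. At each node $uv=s$ we prescribe, modulo a high power of $(u,v)$,
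\begin{equation}
\label{eq:jets}
\psi_1=1,\qquad \Phi_0=h\psi+\kappa s^{8/9}y+y^3,\qquad \Phi_1=h+\kappa's^{8/9}y+\chi y^3.
\end{equation}
Here $h$ and $\psi$ are general linear forms in $u$ and $v^2$, $\chi$ is a general quadratic form in $u$ and $v^2$, and $\kappa$, $\kappa'$ are general constants. All other choices are general. Away from the nodes, the pencil then has a finite number of members with one ordinary double point each. They occur at values $c\ne0,\infty$ which are neither critical values of $\psi$ nor values of $\psi$ on $Z$.

We now work $s$-adically on the annulus $|s|<|u|<1$. The zeros of $h$ lie on the circle $|u|=|s|^{2/3}$. For $|s|^{2/3}<|c|<|s|^{-4/3}$, the zeros of $\psi-c$ and $1-c\chi$ lie off this circle, in distinct residue discs. The term linear in $y$ is then negligible, and $C_c$ is smooth over the annulus. For the other values of $c$, all zeros lie on the circle. Rescaling by integral powers of $s^{1/9}$ reduces $C_c$ there to
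$$\bar h(\bar\psi-\bar c)+\kappa y+y^3=0,\qquad\text{resp.}\qquad \bar h+\kappa'y+(\bar\chi-\bar c)y^3=0,$$
where $\bar c$ is the reduction of $cs^{-2/3}$, resp.\ of $c^{-1}s^{-4/3}$. The singular members of the first pencil occur at the critical values of $\bar\psi\pm(-4\kappa^3/27)^{1/2}/\bar h$. Those of the second occur at the critical values of $\bar\chi$ and of $\bar\chi+4\kappa'^3/(27\bar h^2)$. For general coefficients these critical values are simple and distinct, also for different nodes, and in the first pencil they differ from the critical values of $\bar\psi$. (This can be checked for small $\kappa$, $\kappa'$.)

As our model, take $F$ together with the components on which $|\psi|=|s|^{2/3}$ or $|\psi|=|s|^{-4/3}$. These are a rational tail at each remaining zero and pole of $\psi$, and one rational curve in each annulus. By the above, the punctures specialize to distinct smooth points.

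Let $w$ be the generic point of a component of this model. Off finitely many circles, $C_c$ is the cyclic triple cover of the annulus defined by $h(\psi-c)/(1-c\chi)$. With respect to $u$, the winding number of $h$ is $1$ or $-2$. That of $\psi-c$ is $1$, $0$, or $-2$, and that of $1-c\chi$ is $2$, $0$, or $-4$. The second vanishes unless $|c|<1$, and the third vanishes unless $|c|>1$. So the total winding number is never divisible by $3$.

Hence $C_c$ has semistable reduction after adjoining $s^{1/9}$, and all its vanishing cycles are connected triple covers of vanishing cycles of $F$. By (V3), $V$ is unramified at $w$.
\end{proof}

\section{The group and the variety}
\label{sec:group}

In this section we carry out Step 4. Fix good arcs as in Proposition \ref{good}: one for each divisorial component of $B\smallsetminus B^\circ$ with $F$ smooth, and two for each nodal divisor of $P$. Choose a prime $p\ge5$ and then a line bundle $N$ on $Y$, both large enough for the constructions below. Let $\xi$ be a primitive $p$th root of unity in characteristic $3$, and put $\alpha=-\xi$.

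Let $U\to B^\circ$ be the space of triples
$$([f_0],[f_+],[f_-])\in|N^2|\times|N|\times|N|$$
on $F$ whose zeros are distinct and avoid $D$. We call these zeros \emph{marked points} of types $0$, $+$, $-$. Let $\cK$ be the rank one local system obtained from $f_0^{1/2}$ and $(f_+/f_-)^{1/2p}$, with monodromies $-1$, $\alpha$, $\alpha^{-1}$ at the three types. Put
$$W=H^1(F,j_*(V\otimes\cK)).$$
Rescaling the sections acts by scalars, so $W$ is a projective representation of $\pi_1(U)$. By Lemma \ref{braids}, a fiber of $U\to B^\circ$ has fundamental group $\fB_0\subset\fB$. Let $\sigma\in\fB_0$ be a half twist of two points of type $0$.

A \emph{valued point} of a variety is a point with values in a finitely generated extension of $\bar\Q$, equipped with a divisorial valuation. For a variety over $P_0$, it is \emph{cuspidal} if its image specializes to $o$. A collection of local systems, or of projective representations, is \emph{bounded} if from any valued point one can compute an open subgroup of the inertia group which acts trivially on every member. At a cuspidal point we require the same of the decomposition group.

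\begin{prop}
\label{bounded}
The collection of all $W$, for all $n$ and all admissible colorings, is bounded.
\end{prop}

The proof is given in Section \ref{sec:local}.

\begin{prop}
\label{lifts}
Each of the chosen good arcs has a lift to $U$ after ramification by $3$, and a lift after ramification by $4p$, such that both loops act trivially on every $W$. If two punctures of incompatible colors collide along the arc, as in Lemma \ref{family}, the lifts can be chosen so that no marked point tends to that collision.
\end{prop}

\begin{proof}
For the first lift, take $f_0$, $f_\pm$ general on the limit of $F$ in $Y$. The monodromy is supported in annuli at the nodes of the model and in discs at the double points of $D$. It acts trivially on $H^1$ of each annulus. A double point has equation $r^2=s^m$. Since $V$ is unramified along the special fiber, $(g_1g_2)^m=1$ there. Lemma \ref{twists}(iv) and (i) show that the cube of the loop is trivial.

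For the second lift, ramify by $2$. Insert a rational component at each double point of $D$ to separate its branches, and one at the middle of each annulus. Then $V$ is unramified along the new components as well. For the former this is the relation $(g_1g_2)^m=1$. For the latter it holds because the monodromy of $V$ around a node $uv=s^m$ has order dividing $m$.

Let $G_i$ be the components of the special fiber. Choose distinct integers $n_i$ such that $\sum n_iG_i$ is Cartier. Extend $N$ to two relatively very ample bundles $N_\pm$ differing by this divisor, and take general sections $f_\pm$ of $N_\pm$ and $f_0$ of $N_+^2$. Then $f_+/f_-$ has nonzero winding number around every node. These numbers do not depend on $N$. We take $p$ larger than their absolute values and than all exponents $m$.

After a further ramification by $2p$, the system $V\otimes\cK$ is unramified along every $G_i$, and its monodromy around each node has no eigenvalue $1$. So $H^1$ of each annulus vanishes, and Lemma \ref{twists}(i) applies.

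At a collision of incompatible colors no component need be inserted. By (V1) and Lemma \ref{twists}(iv), $H^1$ of the disc already vanishes.
\end{proof}

We define $Q$ as the quotient of $\pi_1(U)$ by the loops of the following arcs.
\begin{itemize}
\item[(R1)] Arcs in a fiber giving $\sigma^3$, the $p$th powers of the half twists $\sigma_\pm$ of types $\pm$, and the following powers of twists. For a disc without punctures, containing $i\le5$ points of type $0$ and $j\le2$ points of each of the types $\pm$, take the cube of the twist if $i$ is even and the square if $i$ is odd.
\item[(R2)] The lifts of Proposition \ref{lifts}, including a pair for each edge of $\Theta\times\Theta$ and each pair of colors incompatible along it.
\item[(R3)] For each $\omega$, two arcs obtained as follows. Degenerate $F$ to a smooth curve through a general point of $\bigcap_iZ_{\omega,i}$. Let $\delta$ enclose the $c$ colliding punctures and one point of type $0$. Let $\delta'$ enclose $\delta$ and a tight cluster of four more points of type $0$. Take an arc contracting these nested discs, ramified enough to act trivially on all $W$ (Proposition \ref{bounded}). For the second arc, multiply the distance of the cluster from the punctures, and its size, by $s^3$. The two loops differ by $(t_{\delta'}t_\delta^{-1})^3$, where $t_\delta$ denotes the Dehn twist.
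\item[(R4)] Choose a strict normal crossings compactification of $U$, mapping to $P_0$, on which each of the above arcs tends to a smooth point of the boundary. For each boundary component take a power of the meridian, with exponent divisible by $3$, which acts trivially on all $W$ (Proposition \ref{bounded}).
\end{itemize}
Every $W$ is a projective representation of $Q$. For (R1) this is Lemma \ref{twists}. In (R3) each vertex has exactly one color, so $V\otimes\cK$ has trivial monodromy along $\delta$ and $\delta'$, and Lemma \ref{twists}(ii) applies. The list is finite and is computed from $\cT$ alone.

\begin{prop}
\label{finitequot}
The group $Q/\nc\sigma$ is finite.
\end{prop}

\begin{proof}
We apply (c) to the map forgetting $f_0$, and then to the map forgetting $f_\pm$. All meridians have finite order by (R4). A surface braid group modulo its half twists is the first homology of the surface. So the $f_0$-fiber contributes an abelian group generated by meridians, which is finite. We divide by it.

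Points of type $0$ can now be ignored. By (R1), twists about discs with $j=1$ or $2$ have trivial cube and trivial square, so they vanish. The case $j=1$ makes the groups of types $+$ and $-$ commute. The case $j=2$ then gives $\sigma_+^2\sigma_-^2=1$. As $p$ is odd, $\sigma_\pm$ are central in the image of the fiber group. Modulo these elements of finite order, that image is again abelian and generated by meridians. So it is finite, and we divide by it.

There remains a quotient of $\pi_1(B^\circ)$. By (R2), each meridian over smooth $F$ has order dividing $3$ and $4p$, so it vanishes. The group is then a quotient of the fundamental group of the locus of smooth curves in $P$, which is normally generated by the nodal meridians. By Proposition \ref{good}(ii) and (R2), these have order dividing $8p$ and $27$.
\end{proof}

By construction $Q$ is the fundamental group of a root stack over the compactification of $U$. Its weight along the divisor with meridian $\sigma$ is $3$. Let $\cU$ be the finite \'etale cover with group $\nc\sigma$; it is found by coset enumeration.

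We pass to a variety in the usual way, cf.\ \cite{hw}. Take the projective bundle of $(\cO\oplus T_\cU)^{\oplus r}$ over $\cU$, with $r>\dim U+1$. Its coarse space is projective, and the points with nontrivial stabilizer have codimension at least $r$. Let $X$ be a general complete intersection of dimension $\dim U+1$ in the coarse space. It avoids these points, so it is smooth and maps to $\cU$. By Lefschetz,
\begin{equation}
\label{eq:piX}
\pi_1(X)=\nc\sigma\subset Q.
\end{equation}
Let $G$ be the fiber of $X$ over a general point of the divisor with meridian $\sigma$. It has a connected cyclic \'etale cover $\widetilde G\to G$ of degree $3$, a complete intersection curve in the projective fiber. The map $\pi_1(G)\to\pi_1(X)$ factors through the covering group, and a generator of the latter maps to $\sigma$.

\section{Finite quotients}
\label{sec:finite}

In this section we carry out Step 5.

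\begin{prop}
\label{recover}
If $\sigma$ survives in a finite quotient of $Q$, then $\cT$ has a periodic tiling.
\end{prop}

This implies Theorem \ref{construction}(i). Indeed, a proper subgroup of finite index in \eqref{eq:piX} has finite index in $Q$, and its normal core does not contain $\sigma$.

Fix such a finite quotient, and a general fiber of $U\to B^\circ$. Let $\fN$ be the largest normal subgroup of $\fB$ contained in the kernel on $\fB_0$. It has finite index in $\fB_0$, which is finitely generated. We use the following observation.
\begin{itemize}
\item[$(*)$] Suppose that a loop is trivial in $Q$, and that its monodromy is supported in disjoint discs which miss a marked point of each type. Then the monodromy acts trivially on $\fB_0/\fN$. If the loop is a braid, it lies in $\fN$.
\end{itemize}
This holds because $\fB/\fB_0$ has representatives commuting with the monodromy: push the spare points around $F$. The conclusions persist under conjugation by $\fB$ and by $\pi_1(U)$. In particular (R1) holds modulo $\fN$ for all discs.

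Choose a disc containing three clusters $c_1$, $c_2$, $c_3$, each of four points of type $0$. Add a thirteenth point of type $0$. By (d), the braid group of this disc maps to $\fB/\fN$ through $\Sp_{12}(\F_3)$.

Three points of $c_i$ span a symplectic plane $H_i$. Let $\mathrm{GL}_3(\F_3)$ act on $H_1\oplus H_2\oplus H_3$ by the standard representation plus its dual, and trivially on the orthogonal complement. By (d) for $n=7$, the elementary matrix with indices $i$, $j$ lifts to a braid $\lambda_{ij}$ supported in a disc $D_{ij}$ containing just $c_i$ and $c_j$. Modulo $\fN$ we have
\begin{equation}
\label{eq:steinberg}
[\lambda_{ik},\lambda_{kj}]=\lambda_{ij},\qquad [\lambda_{ij},\lambda_{ik}]=[\lambda_{ij},\lambda_{kj}]=1
\end{equation}
for $\{i,j,k\}=\{1,2,3\}$. Also $\lambda_{12}\ne1$, since $\lambda_{12}$ normally generates $\Sp_{12}(\F_3)$ and $\sigma\ne1$.

Let $\Pi^+$ be the fundamental group of the complement in $F$ of the punctures and of the marked points outside the clusters. Let $\fG$ be the pure framed braid group of three points in this complement. It maps to $\fB$ by moving the clusters rigidly. Let $E\subset\fB_0/\fN$ be the subgroup generated by the $\fG$-conjugates of $\lambda_{12}$.

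\begin{lemm}
\label{ring}
The group $E$ is abelian, and $\fG$ acts on it through $(\Pi^+)^3$. Let $\mathcal R$ be the image of $\Z[\Pi^+]$ in $\mathrm{End}(E)$ under the first factor. Then $\mathcal R$ is a nonzero finite ring, and an element of $\mathcal R$ which kills $\lambda_{12}$ is zero.
\end{lemm}

\begin{proof}
The kernel of $\fG\to(\Pi^+)^3$ is normally generated by the twists about the clusters, which are central, and by the full turns $A_{ij}$ of $c_i$ around $c_j$. Since the clusters have even size, these elements act trivially on $\bigoplus H_i$. So they commute with all $\lambda_{ij}$.

Let $\fG_k$ be the normal subgroup which moves only $c_k$. It is generated by $A_{ik}$, $A_{jk}$, and elements supported outside $D_{ij}$. Hence it centralizes $\lambda_{ij}$. Every conjugate of $A_{ik}$ or $A_{jk}$ lies in $\fG_k$. Every conjugate of $A_{ij}$ lies in $\fG_i\cap\fG_j$, so it centralizes $\lambda_{kj}$, $\lambda_{ik}$, and their commutator $\lambda_{ij}$. Thus the kernel centralizes all conjugates of all $\lambda_{ij}$.

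Moving $D_{12}$ rigidly fixes $\lambda_{12}$. So each conjugate of $\lambda_{12}$ is obtained by moving $c_1$ alone, and also by moving $c_2$ alone. By \eqref{eq:steinberg} it therefore commutes with $\lambda_{32}$ and with $\lambda_{13}$, hence with $\lambda_{12}$. So $E$ is abelian. Finally, $\lambda_{12}$ generates $E$ under the second factor, which commutes with $\mathcal R$.
\end{proof}

\begin{lemm}
\label{central}
The meridians of the marked points are central in $\mathcal R$. Those of type $0$ equal $-1$.
\end{lemm}

\begin{proof}
Moving $c_1$ around a point of type $0$ acts by $-1$ on $H_1$ and by $1$ on $H_2$, so it inverts $\lambda_{12}$. Let $\gamma$ bound a disc containing one point of type $+$ and one of type $-$. Apply (R1) to this disc, with and without $c_1$. This gives $\gamma^3=1$ in $\mathcal R$. Adding a point of type $0$ gives $(-\gamma)^2=1$. Hence $\gamma=1$.

So the meridians satisfy $\mu_+\mu_-=1$ along every embedded path joining the two points. Two such paths whose union is a simple loop show that $\mu_+$ commutes with that loop. We obtain in this way a standard system of generators of $\Pi^+$.
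\end{proof}

Put $\Pi=\pi_1(F\smallsetminus D)$. A meridian $\tau\in\Pi$ of a puncture lifts to a meridian in $\Pi^+$. By Lemma \ref{central}, its value in $\mathcal R$ does not depend on the lift. If the puncture lies on $Z_{\omega,i}$, lifting the path of $\tau$ to the universal cover of $S\times S$ gives a vertex $\tilde\omega$ of $\widetilde\Theta\times\widetilde\Theta$ above $\omega$.

\begin{lemm}
\label{lamps}
The value of $\tau$ depends only on $(\tilde\omega,i)$. Denote it by $\tau_{\tilde\omega,i}$. Then
\begin{itemize}
\item[(i)] $(\tau_{\tilde\omega',j}-1)(\tau_{\tilde\omega,i}-1)=0$ if $i$ and $j$ are incompatible along an edge joining $\tilde\omega$ and $\tilde\omega'$;
\item[(ii)] $(\prod_i\tau_{\tilde\omega,i})^3=-1$, for a suitable order of the factors.
\end{itemize}
\end{lemm}

\begin{proof}
Let $\cF\to B^\circ$ be the family of curves $F\smallsetminus D$. Its fundamental group acts on $\Pi$ by conjugation. Let $t\in\pi_1(\cF)$ be any meridian of a vertical divisor over a component of $B\smallsetminus B^\circ$ with $F$ smooth. The loops (R2) give homeomorphisms which are supported near the colliding punctures and induce $t^3$ and $t^{4p}$ on $\Pi$. After conjugation by $\fB$ they fix the clusters, and by $(*)$ they act trivially on $\mathcal R$. Hence $t$ preserves the values of all meridians.

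Adding these vertical divisors to $\cF$ gives, up to codimension $2$, an affine space bundle over $I^\circ$. So the quotient of $\pi_1(\cF)$ by all such $t$ is $\pi_1(I^\circ)$. The divisor $\{w\in Z_{\omega,i}\}$ is irreducible, so its meridians form a single orbit, and the group of its tubular neighborhood centralizes $\tau$. By Lemma \ref{tube}, the image of this group in $\pi_1(I^\circ)$ is the full stabilizer of $\tilde\omega$. This proves the first assertion.

Since $\Pi\to\Gamma^2$ is surjective, it suffices to prove (i) and (ii) for one lift of each edge or vertex.

For (i), take a disc containing just $c_1$, $c_2$, and two colliding punctures $z$, $z'$ of the given colors. Let $\mathfrak L$ be the braid group of these ten points, pure on $z$ and $z'$, and let $A$ be the twist about $z$ and $z'$. By (R2) and $(*)$, both $A^3$ and $A^{4p}$ act trivially on the braids of the marked points modulo $\fN$. So the map from these braids to $\fB/\fN$ factors through $\mathfrak L/\nc A$.

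The kernels of forgetting $z$ and of forgetting $z'$ are normal in $\mathfrak L$ and meet in $\nc A$. So they commute modulo $\nc A$. The motion of $c_1$ around $z$ lies in the first kernel, and so does its commutator with $\lambda_{12}$. The motion of $c_1$ around $z'$ lies in the second. Thus the expression in (i) kills $\lambda_{12}$.

For (ii), the braid $t_{\delta'}t_\delta^{-1}$ of (R3) moves $c_1$ around $\delta$, up to a twist about $c_1$. By $(*)$ its cube lies in $\fN$. By Lemma \ref{central}, $\delta=-\prod_i\tau_{\tilde\omega,i}$ in $\mathcal R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{recover}]
Conjugation by $\Pi$ permutes the $\tau_{\tilde\omega,i}$ through the action of $\Gamma^2$ on the vertices. The meridians themselves are trivial in $\Gamma^2$, so the $\tau_{\tilde\omega,i}$ commute. Since $\mathcal R$ is finite, a subgroup of finite index in $\Gamma^2$ fixes all of them.

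Choose a maximal ideal in the commutative ring which they generate. By Lemma \ref{lamps}(ii), at each vertex some $\tau_{\tilde\omega,i}$ differs from $1$ modulo this ideal. Give the vertex the first such color. The coloring is invariant under a subgroup of finite index, and it is admissible by Lemma \ref{lamps}(i). Now apply Lemma \ref{tilings}.
\end{proof}

\section{Local conditions}
\label{sec:local}

In this section we prove Proposition \ref{bounded} and carry out Step 6.

\begin{lemm}
\label{h1bounded}
Consider a family of smooth punctured curves $C$, with a nonempty finite set $\Xi$ of base points, over a variety mapping to $P_0$. Let a bounded collection of local systems $\cL$ over a finite field of characteristic $\ell$ be given on the total space. Then the collection $H^1(C,\Xi;\cL)$ is bounded.
\end{lemm}

\begin{proof}
Fix a valued point of the base. After a finite extension, $C$ has a stable model in which the punctures and base points are marked. The generic points of the components of the special fiber are valued points of the total space, cuspidal if the given point is. After a computable ramification, all $\cL$ are unramified along these components. A generator $t$ of inertia then satisfies $(t-1)^2=0$, as in Lemma \ref{twists}(i), so $t^\ell=1$.

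In the cuspidal case, cut the geometric fiber into the pieces given by the components and the nodes, and add base points on the cuts. The fundamental groupoid is generated by those of the pieces. An open subgroup of the decomposition group acts on each of them, by topological monodromy over a punctured tubular neighborhood.

By hypothesis each piece has a computable finite characteristic cover which trivializes every $\cL$. Its maximal abelian cover of exponent $\ell$ defines a finite quotient of the groupoid of the piece, through which every $1$-cocycle factors. The subgroup acting trivially on these finite groupoids and on the stalks at $\Xi$ fixes every cocycle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
The local systems $\F_2[\Gamma_n^2]$ are unramified on $S\times S$. A cuspidal point of the family of curves $C$ specializes into $T\times T$, and they split on each component of $T\times T$. So they are bounded.

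Let $\Xi$ be the fiber of $C$ over $w$. An element of a Galois group acts trivially on $V$ if it fixes the points of $C_n$ above $\Xi$ and acts trivially on
$$H^1(C\smallsetminus\pi^{-1}Z,\Xi;\F_2[\Gamma_n^2]).$$
Indeed, this group classifies the double covers of $C_n\smallsetminus\pi^{-1}Z$ trivialized above $\Xi$. So the $V$ are bounded, by Lemma \ref{h1bounded}. Since $\cK$ has order $2p$, a second application of the lemma shows that the $H^1(F^\circ,\Xi;V\otimes\cK)$ are bounded, where $F^\circ$ is the complement of the punctures and marked points. These have the $W$ as subquotients.
\end{proof}

We regard each $W$ as a finite quotient of $\pi_1^{\et}(X_{\bar\Q})$. Let $\Lambda$ be the image of the \'etale fundamental group of a component of the geometric generic fiber of $X\to P_0$. It is topologically finitely generated, and it is normal in the arithmetic fundamental group of any model of $X\to P_0$ over a number field.

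\begin{lemm}
\label{graph}
One can compute a smooth variety $B'$, a point $b\in B'$, a family of stable pointed curves over $B'$, and a map from its generic fiber $C'$ to a fiber of $X\to P_0$, such that
\begin{itemize}
\item[(i)] the base point defines a dominant rational map $\eta\colon B'\dashrightarrow X$;
\item[(ii)] the geometric fundamental group of $C'$ has open image in $\Lambda$;
\item[(iii)] on this group every $W$ factors through the fundamental group of the dual graph of the fiber at $b$.
\end{itemize}
\end{lemm}

\begin{proof}
Take the generic pointed complete intersection curve in the fibers of $X\to P_0$, and a divisorial valuation of its field of definition centered over $o$. After a finite extension, choose a semistable model mapping to $X$. The generic points of its special fiber are cuspidal.

By Proposition \ref{bounded} we can compute a finite Galois cover of the curve which trivializes every $W$ at all valuations above these points. Extend the base again, lift the base point, and take a semistable model of a component of the cover which dominates the first model. Each $W$ is \'etale on this model, and it is trivial on each component of the special fiber. For the components which are contracted in the first model, this holds because they are contracted in $X$. Spread out the stable model, and let $b$ be a general point of the divisor of the valuation.
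\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
It remains to construct the local data and to prove (ii). Choose $k\supset k_0(\mu_3)$ over which $X$, the cover $\widetilde G\to G$, and the data of Lemma \ref{graph} are defined. We require that the components, nodes, and branches of the fiber at $b$ be rational, and that this fiber have stable reduction at every finite place. Let $s=(s_1,\ldots,s_r)$ be local parameters at $b$.

\smallskip
\emph{Definition of $\rho$.} Fix an open characteristic subgroup $\Lambda_0\subset\Lambda$ contained in the image in Lemma \ref{graph}(ii). Finite covers of the dual graph lift to covers of the family over $k[[s]]$ which split along the base point. So the Galois group of $\mathrm{Frac}\,k[[s]]$, acting via $\eta$, fixes $W(\Lambda_0)$ pointwise. This group surjects onto the Galois group of $k$. Hence $\Lambda_0\cap\ker W$ is normal in $\pi_1^{\et}(X)$, and conjugation defines
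$$\rho^W\colon\pi_1^{\et}(X)\to\mathrm{Aut}(W(\Lambda_0)).$$

\smallskip
\emph{Split neighborhoods.} Let $v$ be a finite place, with ring of integers $\mathfrak o_v$ and uniformizer $\varpi$. Express the germ of the family in a chart of the stack of stable pointed curves over $\mathfrak o_v$. The coordinates are algebraic power series with integral constant terms. By Eisenstein's theorem we can compute $m_v$, zero for almost all $v$, such that the family extends to a stable curve over
$$A_v=\mathfrak o_v[[s/\varpi^{m_v}]].$$

Covers of the dual graph of the fiber at $b$ extend to its stable model over $\mathfrak o_v$, by gluing trivial covers. They lift to $A_v$ by proper base change, and they split along the base point. As before, $\eta^*\rho^W$ is trivial over $\mathrm{Frac}\,A_v$. By normality it is trivial at every $k_v$-point of the open polydisc $|s|<|\varpi|^{m_v}$ where $\eta$ is defined.

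As in the effective local analysis of Brauer classes in \cite[\S9]{kt}, the inverse function theorem supplies an explicit open set $\Omega_v$ in the image of this polydisc. It can be centered at the image of any point where $\eta$ is smooth.

\smallskip
\emph{Ramification.} Compute a finite set $\Sigma$ outside which $m_v=0$, the variety $X$ and the cover $\widetilde G\to G$ have good reduction, $s$ is a system of parameters modulo $v$, and $\eta$ is generically smooth modulo $v$. For $v\notin\Sigma$, the $\varpi$-adic valuation of $A_v$ restricts to the valuation of the special fiber of $X$, with ramification index $1$ and separable residue extension. So $\rho^W$ is unramified along the special fiber. By purity it extends to the smooth proper model. Thus $\rho^W_x$ is unramified for all $x\in X(k_v)$, and depends only on the reduction of $x$.

Enlarge $\Sigma$ so that, by the Weil bound, all unramified twists of $\widetilde G\to G$ have points at the places outside $\Sigma$, over $k$ and over its finite extensions. By \cite{mb} there is a finite extension of $k$, split at $\Sigma$, and a point of $B'$ over it at which $\eta$ is smooth and which lies in the above polydiscs at all places over $\Sigma$. We find it by search. Replace $k$ by this extension, and let $x_1$ be the image of the point. For $v\in\Sigma$, center $\Omega_v$ at $x_1$.

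For $v\notin\Sigma$ choose points of $G(k_v)$ whose Frobenius elements in the group $\Z/3$ of $\widetilde G\to G$ are $0$ and $1$. Let $\Omega_v^0$, $\Omega_v^1$ be their residue discs in $X(k_v)$. The restriction of $\rho^W$ to $G$ factors through the product of $\Z/3$ and the Galois group of $k$. So if $\rho^W$ is trivial at both points, then $\rho^W(\sigma)=1$. None of the data constructed so far depends on $W$.

\smallskip
\emph{Nontriviality.} Suppose that $\cT$ has a periodic tiling. By Lemma \ref{tilings} there are representations $W$ with $|\Gamma_n|$ arbitrarily large. There is a normal subgroup $\fB_1$ of finite index in $\fB_0$, independent of $W$, which maps into $\Lambda_0$. If $\rho^W(\sigma)=1$, then all $\fB_0$-conjugates of $W(\sigma)$ centralize $W(\fB_1)$, and hence so does $W(\lambda_{12})$. The latter then has at most $[\fB_0:\fB_1]$ conjugates under $\fB_0$.

On the other hand, a disc with three points of type $0$ has boundary monodromy $-1$. So $W$ has direct summands $V\otimes H_1$ and $V\otimes H_2$, on whose sum $\lambda_{12}$ acts by an elementary block matrix. Moving $c_1$ along $\gamma$ and $c_3$ along $\gamma^{-1}$ is an element of $\fB_0$. Conjugation by it multiplies the off-diagonal entry by the monodromy of $V\otimes\cK$ along $\gamma$. This monodromy permutes the points $\tilde x$ through $\Gamma_n^2$, so it takes at least $|\Gamma_n|^2$ values. The resulting unipotent matrices are distinct modulo scalars.

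Therefore $\rho^W(\sigma)\ne1$ when $|\Gamma_n|$ is large, and $\rho=\rho^W$ satisfies (ii).
\end{proof}

\end{document}
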